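# Quantitative compactness for nonlinear transport equations with BV velocity, and a polynomial bound in Bressan's mixing problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ben Belgacem and Jabin proved compactness for $\partial_tu+\operatorname{div}(af(u))=\nu\Delta u$ when $a\in W^{1,p}$, $p>1$, has bounded divergence. We prove quantitative compactness of bounded solutions for $a\in L^1_tBV_x$, with no $L^\infty$ bound on the divergence. If $f$ is affine, or if $a$ is stationary, the modulus of continuity is a power of $1/|\log h|$. Consequently an incompressible flow of BV cost $\mathcal A$ cannot mix below the scale $\exp(-C(1+\mathcal A)^{C})$. The previous bound was a tower of exponentials. For $p>1$ we prove the loss-free estimate conjectured by Ben Belgacem and Jabin.

## 1. Introduction

### 1.1 Setting

Let $\Omega=\mathbb R^d$ or $\mathbb T^d$, let $\nu\ge0$, and let $f$ be locally Lipschitz. Consider
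$$\partial_tu+\operatorname{div}(a f(u))=\nu\Delta u\quad\text{on }(0,T)\times\Omega,\qquad u(0)=u_0,$$
where $a$ and $\delta:=\operatorname{div}a$ are locally integrable. An *entropy solution* is a bounded $u\in C([0,T];L^1)$ such that, for every $\xi\in\mathbb R$,
$$\partial_t|u-\xi|+\operatorname{div}\big(a\operatorname{sgn}(u-\xi)(f(u)-f(\xi))\big)+\operatorname{sgn}(u-\xi)f(\xi)\,\delta\le\nu\Delta|u-\xi|.\tag{1}$$
Throughout we assume that, for some $M\ge1$ and functions $b(t,x)$ and $\ell(t)\ge0$,
$$\sup_t\big(\|u(t)\|_{1}+\|u(t)\|_\infty\big)\le M,\qquad \|f\|_{W^{1,\infty}(-M,M)}\le M,\qquad\int_0^T\ell\le M,\tag{H1}$$
$$|\delta(t,x)-\delta(t,y)|\le|b(t,x)-b(t,y)|+\ell(t)\,|u(t,x)-u(t,y)|.\tag{H2}$$
Condition (H2) is the structural assumption of [BJ1]. It covers couplings such as $\operatorname{div}a=g(u)$. We do not assume $\delta\in L^\infty$. For a logistic flux with data between its two zeros, the bound on $u$ follows from the maximum principle whatever the size of $\delta$.

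Regularity is measured by
$$\omega(g,h)=\sup_{|z|\le h}\|g(\cdot+z)-g\|_1,\qquad [g]_h=\int_{|z|\le1}\frac{\|g(\cdot+z)-g\|_1}{(|z|+h)^d}\,dz .$$
The trivial bound is $[g]_h=O(|\log h|)$, and any uniform bound $o(|\log h|)$ gives compactness.

### 1.2 Previous results

**The nonlinear equation.** For $a\in W^{1,p}$, $p>1$, with $\delta\in L^\infty$, Ben Belgacem and Jabin [BJ1] bounded $[u(t)]_h$ by the data plus $|\log h|^{1/\min(p,2)}$. They conjectured that this loss can be removed. They also listed BV fields and unbounded divergence as open problems. In [BJ2] they obtained the loss $|\log h|^{1/2}$ for $1<p\le2$ as well, and estimates for $a\in B^1_{p,q}$. These give no information when $q=\infty$, so they do not cover BV.

**The linear equation.** For $p>1$, loss-free logarithmic estimates and exponential lower bounds on mixing are known [CD, Le, HSSS, BN]. For BV fields, well-posedness is due to Ambrosio [Am].

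Bressan [Br] conjectured that mixing to scale $h$ requires a cost $\mathcal A=\int_0^T|Da(t)|(\Omega)\,dt\gtrsim|\log h|$. An asymptotic version holds for time-periodic fields [BCJ], but the recent preprint [SM] constructs superexponentially mixing flows. The best general lower bound I know of is due to Huysmans and Said [HS]; see [Hu] for time-dependent fields. It bounds the mixing scale below by the reciprocal of a tower of exponentials of height $Ce^{C\mathcal A}$.

### 1.3 New results

We distinguish three cases:

- **(L)** $f$ is affine;
- **(S)** $a$ is independent of $t$, and $f$ is arbitrary;
- **(G)** the general case.

For $0<h<H\le1$ set
$$\lambda=\log_2(H/h)\ \text{ in cases (L), (S)},\qquad \lambda=\max\{j\ge0:\exp^{(j)}(1/H)\le1/h\}\ \text{ in case (G)},$$
where $\exp^{(j)}$ is the $j$-fold iterated exponential.

**Theorem A (BV fields).** *There are $\alpha=\alpha(d)\in(0,1)$ and $C=C(d,M)$ with the following property. Let $u$ be an entropy solution satisfying (H1) and (H2), and suppose*
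$$A:=1+\int_0^T\big(\|a(t)\|_1+|Da(t)|(\Omega)\big)\,dt<\infty .$$
*Then, for $0<h<H\le1$,*
$$\sup_{t\le T}\omega(u(t),h)\le CA\left(\omega(u_0,H)+\int_0^T\omega(b(t),H)\,dt+\frac{\nu T}{h^2}+\frac1\lambda\right)^{\alpha}.\tag{2}$$

For example, take $\nu=0$, $u_0\in BV$, $b\in L^1_tBV_x$ and $H=\sqrt h$. In cases (L) and (S) we get $\omega(u(t),h)\lesssim|\log h|^{-\alpha}$, hence $[u(t)]_h\lesssim|\log h|^{1-\alpha}$. Thus the power saving of [BJ1] survives at the endpoint.

**Theorem B (no loss for $p>1$).** *Let $\Omega=\mathbb R^d$, $1<p<\infty$ and $a\in L^1_tW^{1,p}_x$. Under (H1) and (H2), for $0<h\le1/2$,*
$$\sup_{t\le T}[u(t)]_h\le C(d,p,M)\left([u_0]_h+\int_0^T\big([b(t)]_h+\|Da(t)\|_p\big)dt+\frac{\nu T}{h^2}\right).$$

**Corollary C (compactness).** *Let $u_k$ be entropy solutions with $\nu_k\to0$, satisfying (H1) and (H2) with the same $M$. Suppose $u_k(0)$ is precompact in $L^1(\Omega)$ and $b_k$ is precompact in $L^1((0,T)\times\Omega)$. If $a_k$ is bounded in $L^1_tBV(\Omega)$, or in $L^1_tW^{1,p}(\mathbb R^d)$ for some $1<p<\infty$, then $u_k$ is precompact in $L^1_{\rm loc}([0,T]\times\Omega)$.*

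**Corollary D (mixing).** *Let $a\in L^1_tBV(\mathbb T^d)$ be divergence free, with cost $\mathcal A$. Let $u$ be the bounded solution of $\partial_tu+\operatorname{div}(au)=0$ with nonzero, mean-zero datum $u_0\in BV\cap L^\infty$. Then*
$$\|u(T)\|_{W^{-1,1}}\ge\exp\big(-C(d,u_0)\,(1+\mathcal A)^{1/\alpha}\big).$$
*If the flow carries half of the torus to a set occupying between $1/3$ and $2/3$ of every ball of radius $h\le1/2$, then $1+\mathcal A\ge c(d)\,|\log h|^\alpha$.*

The exponent $\alpha$ is effective but not optimized. In case (G) the modulus is still of inverse-tower type. I do not know whether a power of $1/|\log h|$ holds there.

### 1.4 Method

We start from Kruzhkov's doubling of variables and the level-set decomposition used in [BJ1]. As in Bouchut [Bo] and Ambrosio [Am], we use kernels adapted to the direction of $Da$. Directions far from rank one are treated with the constraint $\operatorname{curl}Da=0$, in the spirit of De Philippis and Rindler [DR]. As in [HS], we pigeonhole over scales.

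The main new step is to approximate the direction of $Da$ by matrix fields whose variation *along the flow* is bounded independently of the scale. The fields that produce the commutator belong to the same class at a finer scale. An energy increment argument, like the Hilbert space regularity lemma of Lovász and Szegedy [LS], therefore makes the commutator small. The cost of varying the kernel along the flow is absorbed by Littlewood–Paley orthogonality, because one kernel shape is used on many consecutive scales.

## 2. Preliminaries

Constants $C$ depend only on $d$ and $M$, and also on $p$ in Section 3. Functions on $\mathbb T^d$ are regarded as periodic. Matrices carry the Frobenius product $X:Y$, and $(Da)_{ij}=\partial_ja_i$. We write $\|\cdot\|_{\mathcal M}$ for total variation in space-time.

For a kernel $\psi$, let $\psi_r=r^{-d}\psi(\cdot/r)$. Fix a radial probability density $\varphi\in C_c^\infty(B_1)$ that is positive on $\overline B_{1/2}$.

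We shall use
$$\omega(g,r)\le Cr^{-d}\int_{r/4<|z|<r/2}\|g(\cdot+z)-g\|_1\,dz.\tag{3}$$
To see this, write a shift $|z_0|\le r/16$ as $(z+z_0)-z$, average over $5r/16<|z|<7r/16$, and use the subadditivity of $\omega$.

Suppressing $t$, put
$$W(x,y)=|u(x)-u(y)|,\qquad Q(x,y)=\operatorname{sgn}(u(x)-u(y))\,\big(f(u(x))-f(u(y))\big).$$
Let $\chi_\xi(x)=1$ if $\xi$ lies strictly between $0$ and $u(x)$, and $\chi_\xi(x)=0$ otherwise. Then
$$(W,Q)=\int_{-M}^M(1,f'(\xi))\,\big(\chi_\xi(x)+\chi_\xi(y)-2\chi_\xi(x)\chi_\xi(y)\big)\,d\xi.\tag{4}$$

Add (1) for $u=u(t,x)$ and for $v=u(s,y)$, each with the other as the constant. The terms without derivatives sum to
$$\operatorname{sgn}(u-v)f(v)\big(\delta(t,x)-\delta(s,y)\big)-\operatorname{sgn}(u-v)(f(u)-f(v))\,\delta(s,y).$$
Bound the first term in absolute value, and let $s\to t$ with a time mollifier. This gives
$$\sigma:=\partial_tW+\operatorname{div}_x(a(x)Q)+\operatorname{div}_y(a(y)Q)-\nu(\Delta_x+\Delta_y)W\le\delta(y)Q+M|\delta(x)-\delta(y)|.\tag{5}$$

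Let $c=c(t,x)\ge0$ be bounded and Lipschitz, with bounded second space derivatives. Let $\rho=\rho(y-x)\ge0$ be smooth and compactly supported. Testing (5) with $c\rho$ gives
$$\begin{aligned}\frac d{dt}\iint c\rho W\le{}&\iint\rho\,(W\partial_tc+Q\,a(x)\cdot\nabla c)+\iint c\,\big[\nabla\rho\cdot(a(y)-a(x))+\rho\,\delta(y)\big]Q\\&+M\iint c\rho\,|\delta(x)-\delta(y)|+\nu\iint W(\Delta_x+\Delta_y)(c\rho).\end{aligned}\tag{6}$$
Cutoffs at spatial infinity can be removed because $W+|Q|\le C(|u(x)|+|u(y)|)$.

## 3. Proof of Theorem B

We use the first-order case of the Christ–Journé commutator estimate of Seeger, Smart and Street [SSS]. It was applied to linear mixing in [Le, HSSS]. Suppose $|\hat\kappa|$, $|z|^d|\kappa(z)|$ and $|z|^{d+1}|\nabla\kappa(z)|$ are bounded by $1$. If $p_i\in(1,\infty]$ and $\sum_{i=0}^21/p_i=1$, then
$$\left|\iint\int_0^1\kappa(z)\,g_0(x+sz)\,g_1(x)\,g_2(x+z)\,ds\,dx\,dz\right|\le C\prod_i\|g_i\|_{p_i}.\tag{7}$$

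Apply (6) with $c=1$ and $\rho(z)=\phi(z)(|z|^2+h^2)^{-d/2}$, where $0\le\phi\in C_c^\infty(B_2)$ equals $1$ on $B_1$. By (3),
$$[g]_h\le\int\rho(z)\|g(\cdot+z)-g\|_1dz\le\int\rho(z)\,\omega(g,|z|)\,dz\le C[g]_h.\tag{8}$$
With $z=y-x$ and $\kappa_{ij}=\partial_i(z_j\rho)$, the square bracket in (6) equals
$$\int_0^1\kappa(z):Da(x+sz)\,ds+\rho(z)\int_0^1\big(\delta(x+z)-\delta(x+sz)\big)ds.\tag{9}$$
Outside the first term only *differences* of $\delta$ appear. This is why no bound on $\|\delta\|_\infty$ is needed.

The kernel $\kappa$ satisfies the size and gradient bounds uniformly in $h$. Its integrals over centred balls are uniformly bounded, by the divergence theorem. Hence $\hat\kappa$ is uniformly bounded too.

Insert (4), and apply (7) with exponents $(p,p',\infty)$ or $(p,\infty,p')$. The first term of (9) contributes at most
$$C\|Da\|_p\int_{-M}^M\|\chi_\xi\|_{p'}\,d\xi\le C\|Da\|_p .$$
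By (H2) and (8), the differences of $\delta$ contribute at most $C([b]_h+\ell[u]_h)$. The viscous term is at most $C\nu\|\Delta\rho\|_1\le C\nu/h^2$. Gronwall's lemma finishes the proof. ∎

## 4. Three lemmas

Sections 4–7 are under the assumptions of Theorem A. For $\psi\in C_c^\infty(B_2)$ and $k\in C_c^\infty(B_2\times B_2)$, define
$$U_r^\psi F(x)=\int\psi(w)F(x,x+rw)\,dw,\qquad T_r^kF(x)=\iint k(v,v')F(x+rv,x+rv')\,dv\,dv'.$$

**Lemma 1.** *Let $F\in\{W,Q\}$, and suppose $\psi$ has integral zero. For every $t$, $x_0$ and $R$,*
$$\sum_{r\in2^{\mathbb Z},\,r\le R}\ \int_{B(x_0,R)}|U_r^\psi F|^2\le C\|\psi\|_{C^1}^2\int_{B(x_0,3R)}|u|.$$
*The same holds for $T_r^kF$, with $\|k\|_{C^1}$, if $\iint k=0$.*

*Proof.* By (4),
$$|U_r^\psi F(x)|\le M\int_{-M}^M\Big|\int\psi(w)\chi_\xi(x+rw)\,dw\Big|\,d\xi .$$
Only the values of $\chi_\xi$ in $B(x_0,3R)$ matter. Since $|\hat\psi(\zeta)|\le C\|\psi\|_{C^1}\min(|\zeta|,|\zeta|^{-1})$ and $\int\chi_\xi^2\,d\xi=|u|$, Plancherel's theorem gives the claim.

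For $T^k_r$, let $k_1(v)=\int k(v,v')\,dv'$. The kernel $k-k_1\otimes\varphi$ has mean zero in $v'$, and $k_1\otimes\varphi$ has mean zero in $v$. For each of them, apply the same argument in the mean-zero variable and integrate in the other. ∎

Let $\Gamma(x)=|x|^{1-d}\mathbf 1_{B_1}(x)$. The next lemma is a pointwise form of the DiPerna–Lions commutator bound [DL].

**Lemma 2.** *If $g$ is bounded and Lipschitz and $\psi\in C^1_c(B_1)$, then almost everywhere*
$$|a\cdot\nabla(\psi_s*g)-\psi_s*(a\cdot\nabla g)|\le C\|\psi\|_{C^1}\|g\|_\infty\,\Gamma_s*|Da(t)|.$$

*Proof.* The commutator equals
$$\int(a(x)-a(y))\cdot\nabla\psi_s(x-y)\,g(y)\,dy+\psi_s*(g\delta).$$
Use $|\delta|\,dx\le C|Da|$ and the standard potential estimate
$$s^{-d}\int_{B(x,s)}|a(y)-a(x)|\,dy\le C\int_{B(x,s)}|x-y|^{1-d}\,d|Da|(y).\qquad∎$$

**Lemma 3.** *Let $\nu T\le r^2\le1$.*

(a) $\|\partial_tT_r^kW+a\cdot\nabla T_r^kQ\|_{\mathcal M}\le CA\|k\|_{C^2}$.

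(b) *For each $\tau\in(0,1)$ there is $\tilde Q$, a Lipschitz function of $(u(x),u(y))$ independent of $k$ and $r$, such that*
$$|Q-\tilde Q|\le C\tau,\qquad|\tilde Q|\le C(|u(x)|+|u(y)|),\qquad\|\partial_tT_r^k\tilde Q\|_{\mathcal M}\le\frac{CA\|k\|_{C^2}}{\tau r}.$$

*Proof.* (a) By (5), $\sigma$ is a measure and $\sigma^+\le C(|\delta(x)|+|\delta(y)|)$. Test its definition with $\psi_r(y-x)$, where $0\le\psi\in C_c^\infty$ equals $1$ on $B_4$. Since
$$\|a(\cdot+z)-a\|_1\le|z|\,|Da(t)|(\Omega),$$
the result has modulus at most $CA$. Hence $r^{-d}|\sigma|(\{|x-y|\le4r\})\le CA$.

Next pair $\sigma$ with $r^{-2d}k(\frac{x-z}r,\frac{y-z}r)$. This yields a measure in $(t,z)$ of mass at most $CA\|k\|_\infty$. The distribution in (a) is this measure plus
$$\frac\nu{r^2}T_r^{\Delta k}W+\iint\Big(\frac{a(z+rv)-a(z)}r\cdot\nabla_vk+\frac{a(z+rv')-a(z)}r\cdot\nabla_{v'}k\Big)Q(z+rv,z+rv')\,dv\,dv'.$$
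Both terms have $L^1$ norm at most $CA\|k\|_{C^2}$.

(b) Divide $[-M,0]$ and $[0,M]$ into intervals $I_l$ with lengths in $[\tau/2,\tau]$. Let $g_l\in[0,1]$ be the average of $\chi_\xi$ over $\xi\in I_l$, and set
$$\tilde Q=\sum_l\Big(\int_{I_l}f'\Big)\big(g_l(x)+g_l(y)-2g_l(x)g_l(y)\big).$$
This differs from (4) only through the at most two intervals whose interiors contain $u(x)$ or $u(y)$. The first two bounds follow.

The defect measure in (1) has mass at most $CA$, as one sees by integrating (1). Up to a constant, $g_l$ is a difference of two entropies $|u-\xi|$ divided by $2|I_l|$. Therefore
$$\partial_tg_l=\operatorname{div}V_l+\nu\Delta g_l+m_l,\qquad\|V_l\|_{L^1}+\|m_l\|_{\mathcal M}+\sup_t\|g_l\|_1\le CA/\tau.$$
Mollify $g_l$ in time and differentiate $T_r^k\tilde Q$ by the product rule. Move the space derivatives onto $k$, and bound the undifferentiated factor by $1$. This gives the third bound, uniformly in the mollification. ∎

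## 5. Kernels for a fixed matrix

**Convention.** Fix $0<\eta\le\min(\eta_0,1/A)$, where $\eta_0=\eta_0(d,M)$ is small. The letter $\Lambda$ denotes a bound of the form $\eta^{-C(d)}$, which may change from line to line. It absorbs $A$ and the constants $C$. It never depends on $R$ or $L$, nor on the parameter $N$ of Section 6.

Let $R\le1$ and $L\geq2$ be powers of $2$, with $\nu T\le(4^{-L}R)^2$. A *block* is a set of $L$ scales
$$J=\{2^{-l}R:\ L<l\le2L\}.$$
A bar denotes the average over $r\in J$; for example $\bar U^\psi=L^{-1}\sum_{r\in J}U_r^\psi$. Put
$$\|G\|_*=\sup_t\big(\|G(t)\|_2+\|\Gamma_R*|G(t)|\|_\infty\big).$$

Suppose $|G|\le\Lambda$ and $\int_{B(x_0,R)}|G|^2\le\Lambda L^{-1}\int_{B(x_0,6R)}|u|$ for all $t$ and $x_0$. Then
$$\|G\|_*\le\Lambda L^{-1/(2d)}.\tag{10}$$
For the $L^2$ norm, integrate in $x_0$. For the other term, use Hölder's inequality with $\Gamma\in L^{2d/(2d-1)}$.

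By Lemma 1, (10) holds for $G=\bar U^\psi W$ and $G=\bar U^\psi Q$ whenever $\int\psi=0$ and $\|\psi\|_{C^1}\le\Lambda$.

To a probability density $\rho\in C_c^\infty(B_1)$ we associate the matrix kernels
$$\kappa_{ij}(w)=\partial_i(w_j\rho),\qquad k(v,v')=\kappa(v'-v)\int_0^1\varphi_{\eta^2}\big((1-s)v+sv'\big)\,ds.\tag{11}$$
They satisfy $\iint k=0$ and $\iint|k:X|=\|\operatorname{div}(\rho Xw)\|_1$ for every matrix $X$.

**Proposition 4.** *There is a power of two $m\le\Lambda$ such that the following holds when $L\ge m$. For each trace-free $X$ with $|X|\le2$, there are a probability density $\rho\in C_c^\infty(B_1)$ and a linear map $F\mapsto ZF$ into matrix fields. They satisfy $\|\rho\|_{C^3}\le\Lambda$ and $\|\nabla\rho\|_1\le C/\eta$, with $\rho=\varphi$ if $X=0$. Moreover, with $k$ as in (11):*

1. $|ZQ:X|\le C\eta$ *everywhere.*
2. *For bounded Lipschitz $c$,*
$$\Big|\int c\,(ZQ-\bar T^kQ):dDa(t)\Big|\le\Lambda R\,\|\nabla c\|_\infty|Da(t)|(\Omega).$$
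3. $\|ZF\|_\infty+4^{-L}R\|\nabla ZF\|_\infty\le\Lambda\|F\|_\infty$. *Also $\sup_t\|ZF\|_1\le\Lambda$ for $F=W,Q,\tilde Q$.*
4. $\|ZQ\|_*\le\Lambda L^{-1/(2d)}$.
5. $\|\partial_tZW+a\cdot\nabla ZQ\|_{\mathcal M}\le\Lambda$ *and* $\|\partial_tZ\tilde Q\|_{\mathcal M}\le\Lambda4^L/(\tau R)$.

*Proof.* For $X=0$, take $\rho=\varphi$ and $Z=\bar T^k$. Otherwise there are two cases.

*Case 1: $X$ is within $\eta^2$ of a matrix of rank at most one.* Since $\operatorname{tr}X=0$, we can write $X=e\otimes e'+O(\eta^2)$ with $|e'|=1$, $e\perp e'$ and $|e|\le C$. Take
$$\rho(w)=\eta^{-1}\varphi\big(w+(\eta^{-1}-1)(w\cdot e')e'\big),\qquad Z=\bar T^k.$$
On the support of $\rho$ we have $|w\cdot e'|\le\eta$. Also $\|e\cdot\nabla\rho\|_1\le C$ and $\|\nabla\rho\|_1\le C/\eta$. Hence $\|\operatorname{div}(\rho Xw)\|_1\le C\eta$, which gives property 1. Property 2 is trivial.

*Case 2: the distance exceeds $\eta^2$.* Take $\rho=\varphi$. The least eigenvalue of $S=|X|^2I-X^{\mathsf T}X$ is the square of that distance, so $\|S^{-1}\|\le\eta^{-4}$. Define
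$$V(x)=S^{-1}x\,\varphi(x),\qquad\Psi_{ij}=X_{ij}\operatorname{div}V-\sum_lX_{il}\,\partial_lV_j.$$
Direct calculation gives
$$\sum_j\partial_j\Psi_{ij}=0,\qquad\Psi:X=\operatorname{div}(SV)=\operatorname{div}(x\varphi),\qquad\|\Psi\|_{C^1}\le\Lambda.$$
In particular $\Psi_s:X=-s\,\partial_s\varphi_s$.

Divide $J$ into groups of $m$ consecutive scales, and let $r^+$ be the largest scale in the group of $r$. Set
$$ZF=\frac1L\sum_{r\in J}\Big(T_r^kF-\int_{r/m}^{r^+}\Psi_s*(T_r^kF:X)\,\frac{ds}s\Big).\tag{12}$$
With $\zeta^r=T_r^kQ:X$, we obtain
$$ZQ:X=\frac1L\sum_{r\in J}(\zeta^r-\varphi_{r/m}*\zeta^r)+\frac1L\sum_{r\in J}\varphi_{r^+}*\zeta^r.$$
The first average is at most $C\|k\|_{C^1}/m$ in modulus. For the second, apply Cauchy–Schwarz and Lemma 1 to each group, on balls of radius $r^+$. This bounds it by $C\|k\|_{C^1}m^{-1/2}$. Since $k$ does not depend on $m$, a choice $m\le\Lambda$ gives property 1.

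The rows of $\Psi$ are divergence free, so $\int\Psi_s(y-x):dDa(y)=0$ for every $x$. Therefore
$$\int c\,(\Psi_s*\zeta^r):dDa=\iint\zeta^r(x)\,(c(y)-c(x))\,\Psi_s(y-x):dDa(y)\,dx .$$
As $s\le R$ and $\int_{r/m}^{r^+}ds/s\le2m$, property 2 follows.

*Properties 3–5.* In all cases $Z$ has the form (12), possibly with $\Psi=0$. The convolution kernels there are supported in $B_R$ and have $L^1$ norm at most $\Lambda$. This gives property 3. Together with Lemma 1 and (10), it gives property 4. Property 5 follows from Lemma 3, using Lemma 2 to commute $a\cdot\nabla$ with each convolution by $\Psi_s$. ∎

Fix a bound $\Lambda_1=\eta^{-C(d)}$ for $\|ZQ\|_\infty$, valid for all $X$ and all blocks. Using a fine lattice, choose a smooth partition of unity $(\theta_j)$ on the unit ball of trace-free matrices with these properties:

- $\theta_j$ is supported within distance $\eta/\Lambda_1$ of a trace-free matrix $X_j$ with $|X_j|\le2$;
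- $X_0=0$ and $\theta_0(0)=1$;
- the number of indices and the norms $\|\theta_j\|_{C^2}$ are at most $\Lambda$.

Write $\rho^j$, $k^j$ and $Z^j$ for the objects attached to $X_j$.

## 6. The estimate on one block

Let $N$ be a power of two with $\eta^{-C_*}\le N<2\eta^{-C_*}$. Here $C_*=C_*(d)$ is so large that $\Lambda/N\le\eta$ for each of the finitely many bounds $\Lambda$ in the proof. Starting from the power of two $R_0\in(H/2,H]$, define
$$N_i=\begin{cases}N&\text{in cases (L), (S)},\\ N/R_i&\text{in case (G)},\end{cases}\qquad L_i=N_i^{4d},\qquad R_{i+1}=8^{-L_i}R_i .$$
Let $n=\lceil(\Lambda_1/\eta)^2\rceil$. Until the last step we assume
$$R_n\ge h,\qquad\nu T\le h^2.\tag{13}$$

Set
$$\mathcal D=\partial_t+f'a\cdot\nabla\ \text{ in case (L)},\qquad\mathcal D=(\partial_t,\ a\cdot\nabla)\ \text{ in cases (S), (G)}.$$
Let $\mathcal C_i$ be the set of Lipschitz, trace-free matrix fields $P$ on $[0,T]\times\Omega$ such that
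$$\|P\|_\infty\le N,\qquad\sup_t\|P(t)\|_2\le N,\qquad\|\nabla P\|_\infty\le\frac1{NR_i},\qquad\|\mathcal DP\|_{L^1}\le N_i.\tag{14}$$
In case (S) we also require $P$ to be independent of $t$. These sets are convex, contain $0$, and increase with $i$.

Fix $i<n$ and $P\in\mathcal C_i$, and use the block with $R=R_i$ and $L=L_i$. The right side of (10) is now $\Lambda N_i^{-2}$. Define
$$\tilde P=\varphi_R*P,\qquad c_j=\theta_j\Big(\frac{\tilde P}{\sqrt{1+|\tilde P|^2}}\Big),\qquad\mathcal Z=\sum_jc_j\,Z^jQ,\qquad E(t)=\int\bar U^\varphi W\,dx.$$
Let $\mathcal Z^\circ$ be the trace-free part of $\mathcal Z$. By property 1 and $|P-\tilde P|\le1/N$,
$$|\mathcal Z^\circ|\le\Lambda_1,\qquad|\mathcal Z^\circ:P|\le C\eta\,(1+|P|).\tag{15}$$
By (14),
$$R\|\nabla c_j\|_\infty+R^2\|\nabla^2c_j\|_\infty\le\Lambda/N,\qquad\|c_j(t)-\theta_j(0)\|_2\le\Lambda N.\tag{16}$$
Lemma 2 gives $|\mathcal Dc_j|\le\Lambda\,\Gamma_R*(|\mathcal DP|+N|Da|)$. Consequently
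$$\|\mathcal Dc_j\|_{L^1}\le\Lambda N_i,\qquad\int_0^T\!\!\int|\mathcal Dc_j|\,|G|\le\Lambda N_i\|G\|_*.\tag{17}$$

**Proposition 5.** *For every $t\le T$,*
$$E(t)\le E(0)+C\int_0^t\ell E+C\eta A+\Lambda\Big(\int_0^T\omega(b,H)+\frac{\nu T}{h^2}\Big)+\int_0^t\!\!\int\mathcal Z^\circ:dDa .$$

*Proof.* We first compare kernels. Let $\psi^j\in C_c^\infty(B_2)$ be probability densities with $\|\psi^j\|_{C^1}\le\Lambda$. Since $\sum_jc_j=1$,
$$\sum_j\int c_j\bar U^{\psi^j}W=\int\bar U^{\psi^0}W+\sum_j\int(c_j-\theta_j(0))\,\bar U^{\psi^j-\varphi}W.$$
By (10) and (16), the last sum has modulus at most $\eta$. Using $\rho^0=\varphi$ and (3), we get
$$\Big|\sum_j\int c_j\bar U^{\rho^j}W-E\Big|\le\eta,\qquad\sum_j\int c_j\bar U^{\psi^j}W\le CE+\eta.\tag{18}$$
By (H2), it follows that
$$\frac1L\sum_{r,j}\iint c_j(x)\psi^j(w)\,|\delta(x+rw)-\delta(x)|\,dw\,dx\le\Lambda\,\omega(b,H)+C\ell\,(E+\eta).\tag{19}$$

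Apply (6) with $c_j(t,x)\rho^j_r(y-x)$, sum over $j$, and average over $r\in J$. By (18), the time integral of the left side is $E(t)-E(0)+O(\eta)$. The third term on the right is controlled by (19). The fourth is at most $\Lambda\nu/h^2$.

*The first term.* Since $\sum_jc_j=1$, it equals
$$\sum_j\int\big(\partial_tc_j\ \bar U^{\rho^j-\varphi}W+a\cdot\nabla c_j\ \bar U^{\rho^j-\varphi}Q\big).$$
In case (L) we have $Q=f'W$, so the two derivatives combine into $\mathcal Dc_j$. In all three cases, (10) and (17) bound the time integral by $\Lambda N_i\cdot N_i^{-2}\le\eta$.

*The second term.* At scale $r$ it is
$$\sum_j\iint c_j(x)\Big[\nabla\rho^j(w)\cdot\frac{a(x+rw)-a(x)}r+\rho^j(w)\,\delta(x+rw)\Big]Q(x,x+rw)\,dw\,dx.$$
In the difference quotient, replace $a$ by $\tilde a=\varphi_{\eta^2r}*a$. We have
$$\|a-\tilde a\|_1\le\eta^2r\,|Da(t)|(\Omega),\qquad\|\nabla\rho^j\|_1\le C/\eta,\qquad c_j(x)=c_j(x+rw)+O(\Lambda/N).$$
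Since the $c_j$ sum to one, the total error is at most $C\eta|Da(t)|(\Omega)$.

As in (9), the bracket becomes
$$\int_0^1\kappa^j(w):D\tilde a(x+srw)\,ds+\rho^j(w)\int_0^1\big(\delta(x+rw)-\operatorname{div}\tilde a(x+srw)\big)ds.$$
In the second part, add and subtract $\delta(x)$. It is then controlled by (19), used once with $\psi^j=\rho^j$ and once with
$$\psi^j(z)=\int_0^1\!\!\int\rho^j(w)\,\varphi_{\eta^2}(z-sw)\,dw\,ds .$$

In the first part, write $D\tilde a(x+srw)=\int\varphi_{\eta^2r}(x+srw-y)\,dDa(y)$, and substitute $x=y+rv$, $w=v'-v$. Replace $c_j(y+rv)$ by $c_j(y)$. By (11), the result is $\sum_j\int c_j\,T_r^{k^j}Q:dDa(t)$. After averaging over $r$, property 2 replaces this by $\int\mathcal Z:dDa(t)$. By (16), each of these two replacements costs at most $\eta|Da(t)|(\Omega)$.

*The trace.* It remains to estimate $\int|\mathcal Z||\delta|$. Property 4 gives $\|\mathcal Z\|_*\le\eta$. By (H2),
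$$|\delta(x)|\le\varphi_R*|\delta|(x)+\int\varphi_R(z)|b(x)-b(x-z)|\,dz+\ell\,\big(|u|+\varphi_R*|u|\big)(x).$$
Hence
$$\int|\mathcal Z||\delta|\le C\eta\,|Da(t)|(\Omega)+\Lambda\,\omega(b,H)+C\eta\,\ell .$$
Integrating all these estimates in time proves the proposition. ∎

## 7. Proof of Theorem A

### Step 1: choice of the block

Let $\mu=A^{-1}|Da(t)|\,dt$, a measure of mass at most one. Write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm on trace-free matrix fields in $L^2(\mu)$. Let $\Pi$ be the trace-free part of $dDa/d|Da|$, so that $\|\Pi\|\le1$.

Let $P_i$ be the projection of $\Pi$ onto the closure $\overline{\mathcal C_i}$ in $L^2(\mu)$. It satisfies
$$\langle\Pi-P_i,\,Y-P_i\rangle\le0\qquad\text{for all }Y\in\overline{\mathcal C_i}.\tag{20}$$
Taking $Y=0$ shows that $\|P_i\|\le1$ and $\|\Pi-P_i\|\le1$. Since the sets are nested, (20) also gives
$$\|P_{i+1}-P_i\|^2\le\|\Pi-P_i\|^2-\|\Pi-P_{i+1}\|^2.$$
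So some $i<n$ has $\|P_{i+1}-P_i\|\le n^{-1/2}\le\eta/\Lambda_1$. Fix this $i$, and choose $P\in\mathcal C_i$ with $\|P-P_i\|\le\eta/\Lambda_1$. We apply Section 6 with this $P$.

Fix $t\le T$ and put $Y=\mathbf 1_{[0,t]}\mathcal Z^\circ$. The last term in Proposition 5 is $A\langle Y,\Pi\rangle$, and
$$\langle Y,\Pi\rangle=\langle Y,P\rangle+\langle Y,P_{i+1}-P\rangle+\langle Y,\Pi-P_{i+1}\rangle.\tag{21}$$
By (15), the first two terms are at most $C\eta$.

### Step 2: the commutator field is admissible at the next level

Define $Y'$ as follows.

- In case (L), let $Y'=Y$.
- In case (S), let $Y'=T^{-1}\int_0^TY\,ds$. Then $\langle Y-Y',\Pi-P_{i+1}\rangle=0$, because $|Da|$, $\Pi$ and $P_{i+1}$ do not depend on time.
- In case (G), define $Y'$ like $Y$, with $\tilde Q$ in place of $Q$. By property 3, we can choose $\tau^{-1}\le\Lambda$ so that $\|Y-Y'\|_\infty\le\eta$.

We claim that $Y'/\eta\in\overline{\mathcal C_{i+1}}$. Property 3 and (16) give
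$$\|Y'\|_\infty+\sup_s\|Y'(s)\|_2\le\Lambda\le\eta N,\qquad\|\nabla Y'\|_\infty\le\frac{\Lambda4^L}R\le\frac\eta{NR_{i+1}},$$
where we used $2^L\ge N^2$. It remains to bound $\mathcal DY'$.

In cases (L) and (G), extend $Y'$ and $a$ by zero to all times. The jumps of $Y'$ at times $0$ and $t$ have mass at most $\Lambda$, by property 3.

*Case (L).* We have
$$\mathcal D(c_jZ^jQ)=(\mathcal Dc_j)\,Z^jQ+f'c_j\,(\partial_tZ^jW+a\cdot\nabla Z^jQ).$$
By (17) and property 4, the first term has mass at most $\Lambda/N$. By property 5, the second has mass at most $\Lambda$. Thus $\|\mathcal DY'\|_{\mathcal M}\le\Lambda$, *independently of $N$ and of the scale*.

*Case (S).* Here $\|\mathcal DY'\|_{L^1}=\|a\cdot\nabla\int_0^t\mathcal Z^\circ\,ds\|_{L^1(\Omega)}$. The terms in which $c_j$ is differentiated are bounded as in case (L). The $c_j$ are independent of time, and integrating property 5 over $(0,t)$ gives
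$$\Big\|a\cdot\nabla\int_0^tZ^jQ\,ds\Big\|_1\le\Lambda+2\sup_s\|Z^jW(s)\|_1\le\Lambda .$$
Again $\|\mathcal DY'\|_{L^1}\le\Lambda$.

*Case (G).* By (17) and properties 3 and 5,
$$\|\mathcal DY'\|_{\mathcal M}\le\Lambda\,(N_i+4^L/R),\qquad\text{while}\qquad N_{i+1}=8^LN_i=8^LN/R.$$

In all three cases, therefore, $\|\mathcal DY'\|_{\mathcal M}\le\eta N_{i+1}/2$. In case (S) the field $Y'$ is Lipschitz, and the claim is proved.

In the other two cases, mollify $Y'$ in time at scale $\varepsilon$. This gives Lipschitz fields and preserves the first three bounds. The commutator of the mollification with $a\cdot\nabla$ has $L^1$ norm at most
$$\|\nabla Y'\|_\infty\sup_{|s|\le\varepsilon}\|a(\cdot+s,\cdot)-a\|_{L^1},$$
which tends to zero. So the mollified fields belong to $\eta\,\mathcal C_{i+1}$ for small $\varepsilon$. Because $u\in C_tL^1$, they converge to $Y'$ boundedly and pointwise, except at the times $0$ and $t$. These two time slices are $\mu$-null, which proves the claim.

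By (20),
$$\langle Y',\Pi-P_{i+1}\rangle\le\eta\,\langle P_{i+1},\Pi-P_{i+1}\rangle\le\eta .$$
Hence (21) is at most $C\eta$, for every $t$ and with the same block.

### Step 3: conclusion

We have $E(0)\le\omega(u_0,H)$. By (3) and (13), $\omega(u(t),h)\le CE(t)$. Proposition 5 and Gronwall's lemma now give
$$\sup_t\omega(u(t),h)\le C\eta A+\Lambda\,\mathcal E,\tag{22}$$
where $\mathcal E$ is the quantity in parentheses in (2).

We check when $R_n\ge h$. In cases (L) and (S),
$$\log_2(H/R_n)\le3nN^{4d}+1 .$$
In case (G), $N_{i+1}=N_i\,8^{N_i^{4d}}\le\exp(\exp N_i)$ and $N_0\le2N/H\le\exp^{(N)}(1/H)$. Hence
$$1/R_n\le\exp^{(N+2n)}(1/H).$$
In every case it suffices that $\lambda\ge4nN^{4d}$.

Since $n$ and $N$ are bounded by powers of $1/\eta$ depending only on $d$, we can fix $\alpha=\alpha(d)\in(0,1)$ such that $4nN^{4d}\le\eta^{-1/\alpha}$. Now set $\eta=\mathcal E^\alpha$.

If $\eta>\min(\eta_0,1/A)$, then (2) follows from $\omega(u,h)\le2M$. Otherwise $\lambda\ge1/\mathcal E=\eta^{-1/\alpha}$ and $\nu T/h^2\le\mathcal E\le1$, so (13) holds. Also $\Lambda\mathcal E\le\Lambda/N\le\eta$. Thus (22) gives (2). ∎

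## 8. Proofs of the corollaries

**Corollary C.** In the BV case, apply (2). Let $k\to\infty$, then $h\to0$, then $H\to0$. This gives
$$\lim_{h\to0}\ \limsup_{k}\ \sup_t\,\omega(u_k(t),h)=0.$$
In the Sobolev case the same limit follows from Theorem B. Indeed, (8) gives $|\log h|\,\omega(g,h)\le C[g]_h$, and the data terms are $o(|\log h|)$ uniformly in $k$, by precompactness.

For fixed $h$, the equation shows that $\varphi_h*u_k$ is bounded in $W^{1,1}_{\rm loc}([0,T]\times\Omega)$. Since $\|u_k-\varphi_h*u_k\|_1\le\omega(u_k,h)$, the sequence $u_k$ is precompact. ∎

**Corollary D.** By [Am], bounded solutions are renormalized, belong to $C_tL^1$, and conserve all $L^q$ norms. In particular they are entropy solutions.

Pass to the frame moving with the spatial mean of $a$. Poincaré's inequality then gives $A\le C(1+\mathcal A)$. Theorem A, in case (L) with $b=0$, $\ell=0$, $\nu=0$ and $H=\sqrt h$, yields
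$$\omega(u(T),h)\le C(d,u_0)\,(1+\mathcal A)\,|\log h|^{-\alpha}\qquad(h\le1/2).\tag{23}$$
On the other hand,
$$\|u_0\|_1=\|u(T)\|_1\le\omega(u(T),h)+Ch^{-1}\|u(T)\|_{W^{-1,1}}.$$
Choose $|\log h|=C'(1+\mathcal A)^{1/\alpha}$, with $C'$ so large that the right side of (23) is at most $\|u_0\|_1/2$. This proves the first assertion.

For the second, let $u_0=\pm1$ on the two halves of the torus. The averages of $u(T)$ over balls of radius $h$ have modulus at most $1/3$, while $|u(T)|=1$. Hence $\omega(u(T),h)\ge2/3$, and (23) gives the result. ∎
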